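\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\x}{\mathbf x}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\VR}{\mathcal V_{\R}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Uniform Fourier decay in $\R^4$]{Uniform Fourier decay for real-analytic hypersurfaces in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the oscillation index of every real-analytic function of three variables is stable under linear perturbations. Thus the Fourier transform of a smooth measure on an arbitrary real-analytic hypersurface in $\R^4$ decays in all directions, up to logarithms, at the rate given by the worst pointwise index. We also obtain the corresponding uniform sublevel set estimate. Both statements are false in $\R^5$. The proof locates a fixed point of complex conjugation in the dual complex of a resolution of singularities, and uses the linearity of the perturbation to turn it into a real divisor.
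\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec-intro}

The decay of the Fourier transform of a surface-carried measure is a basic input in the study of maximal averages, Fourier restriction and lattice points. Along one direction it is the decay of an oscillatory integral with a fixed phase, which can be computed by resolution of singularities \cite{Var,CGP}. Applications require a bound in all directions at once, and a change of direction adds a linear function to the phase. The purpose of this article is to show that, for real-analytic phases in three variables, such a perturbation never lowers the rate of decay. This yields
\begin{enumerate}[(i)]
\item the sharp exponent of uniform Fourier decay for every real-analytic hypersurface in $\R^4$,
\item the sharp uniform bound for the part of such a hypersurface lying near a hyperplane, and
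\item a characterization of the hypersurfaces in $\R^4$ whose maximal operator is bounded on $L^p$ for all $p>2$.
\end{enumerate}

\subsection{Description of the problem}
Let $F$ be a nonconstant real-analytic function near the origin in $\R^n$, with $F(\mathbf 0)=0$ and $\nabla F(\mathbf 0)=\mathbf 0$. For a smooth amplitude $\chi$ of small support, put
\[
\mathcal I(\lambda,\xi)=\int e^{i(\lambda F(\x)+\xi\cdot\x)}\chi(\x)\,d\x .
\]
The \emph{oscillation index} $\rho_0(F)$ is the supremum of all $\rho$ such that $\mathcal I(\lambda,\mathbf 0)=O(|\lambda|^{-\rho})$ for every $\chi$ supported in some fixed neighborhood of the origin. The \emph{critical integrability index} $\mu_0(F)$ is the supremum of all $c$ such that $|F|^{-c}$ is integrable near the origin. Collins, Greenleaf and Pramanik \cite{CGP} identify $1/\mu_0(F)$ with the \emph{height} of $F$, a supremum of Newton distances over local coordinate systems. The question is whether these pointwise indices control $\mathcal I(\lambda,\xi)$ uniformly in $\xi$; see \cite[Problem A]{Mul}.

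Arnold \cite{Arn} asked whether the decay is stable under all small perturbations of the phase. For $n=2$ this is Karpushkin's theorem \cite{Kar}. Phong, Stein and Sturm \cite{PSS} gave another approach to the stability of $\mu_0$, and Ikromov and M\"uller \cite{IM} treated linear perturbations of smooth phases of finite type. For $n=3$, Varchenko \cite{Var} showed that Arnold's question has a negative answer. The holomorphic stability theorems of Phong and Sturm \cite{PS} and Demailly and Koll\'ar \cite{DK} hold in all dimensions, but they concern the complex index, which can be smaller than $\mu_0(F)$.

Varchenko's perturbation is nonlinear, so it leaves the problem of Fourier decay in $\R^4$ open. The results there that we know of need additional hypotheses: convexity \cite{BNW}, conditions on the Newton polyhedron \cite{Gre}, or identically vanishing Gaussian curvature, as in the recent work of Ikromov and Toshpulatov \cite{IT}.

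\subsection{Statement of the results}
In the next two theorems $F$ is as above and $n=3$.

\begin{theorem}\label{thm-fourier}
There is a neighborhood $U$ of the origin such that, for every $\chi\in C_0^\infty(U)$ and all $(\lambda,\xi)\in\R\times\R^3$,
\begin{equation}\label{eq-fourier}
|\mathcal I(\lambda,\xi)|\le C_\chi\,\Lambda^{-\rho_0(F)}(\log\Lambda)^2,\qquad \Lambda=2+|\lambda|+|\xi|.
\end{equation}
If the Hessian matrix of $F$ vanishes at the origin, then $\rho_0(F)=\mu_0(F)$ is the reciprocal of the height.
\end{theorem}

\begin{theorem}\label{thm-sublevel}
Let $\mu=\min\{\mu_0(F),1\}$. There are a neighborhood $U$ of the origin and a constant $C$ such that, for every affine function $\ell$ and all $0<\epsilon<1/2$,
\[
\bigl|\{\x\in U:|F(\x)-\ell(\x)|\le\epsilon\}\bigr|\le C\epsilon^{\mu}\bigl(\log(1/\epsilon)\bigr)^2 .
\]
\end{theorem}

Let $S\subset\R^4$ be a real-analytic hypersurface containing no open piece of a hyperplane, with surface measure $\sigma$. For $y\in S$, let $\rho(y)$ be the oscillation index of the function whose graph over the tangent plane at $y$ is $S$.

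\begin{corollary}\label{cor-surface}
The function $\rho$ is lower semicontinuous on $S$. If $\psi\in C_0^\infty(S)$ and $\rho_*$ is the minimum of $\rho$ on the support of $\psi$, then
\[
|\widehat{\psi\,d\sigma}(\zeta)|\le C|\zeta|^{-\rho_*}(\log|\zeta|)^2,\qquad |\zeta|\ge2 .
\]
\end{corollary}

Iosevich and Sawyer \cite{IS2} conjectured that, for $p>2$, the maximal operator $\mathcal Mf(y)=\sup_{r>0}|\int_S f(y-ry')\,d\sigma(y')|$ is bounded on $L^p$ exactly when
\begin{equation}\label{eq-IS}
\int_S\operatorname{dist}(y,H)^{-1/p}\,d\sigma(y)<\infty\quad\text{for every hyperplane $H\not\ni0$.}
\end{equation}
For surfaces in $\R^3$ see \cite{IKM,LLOO}. Together with the work of Oh \cite{Oh} and of Lee, Lee, Oh and Oh \cite{LLOO}, Corollary \ref{cor-surface} gives the following case in $\R^4$.

\begin{corollary}\label{cor-max}
Let $S\subset\R^4$ be a compact real-analytic hypersurface without boundary. Then $\mathcal M$ is bounded on $L^p(\R^4)$ for all $p>2$ if and only if \eqref{eq-IS} holds for all $p>2$.
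\end{corollary}

\noindent{\bf Remarks:}
\begin{enumerate}[1.]
\item The critical point need not be isolated, and no nondegeneracy or choice of coordinates is assumed.
\item The powers of $\Lambda$ and $\epsilon$ are optimal. The square of the logarithm is needed for $F=x_1^2x_2^2x_3^2$. We do not determine the best logarithmic factor for each individual $F$.
\item Both theorems fail for $n=4$; see \S\ref{sec-comparison}.
\item When the Hessian matrix is nonzero, Theorem \ref{thm-fourier} reduces to Karpushkin's theorem. The new case is that of a vanishing Hessian matrix.
\item We do not treat phases that are merely smooth, or maximal operators whose critical exponent exceeds $2$.
\end{enumerate}

\subsection{Layout}
If Theorem \ref{thm-sublevel} fails, it fails along a curve $\ell_t$ of affine functions. The failure is then detected by a divisor $E$ with real points on a resolution of $F-\ell_t$ in the variables $(\x,t)$. In \S\ref{sec-resolution} we show that the divisors which are at least as singular as $E$, real or not, form a contractible complex. Smith theory then gives a direction at $E$ which is fixed by complex conjugation. Such a direction need not be real, and this is the mechanism behind Varchenko's example. In \S\ref{sec-main} we use the fact that $\partial_t(F-\ell_t)$ is affine to find two additive group actions on $E$. They allow us to replace the fixed direction by a real one, contradicting an extremal choice of $E$.

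Algebraic background is collected in \S\ref{sec-review}, and the results stated above are deduced in \S\ref{sec-proofs}. The contractibility is proved in \S\ref{sec-appendix}, by the method of de Fernex, Koll\'ar and Xu \cite{DFKX} and Nakamura \cite{Nak}. The passage from a valuation to locally nilpotent derivations follows an idea of Makar-Limanov \cite{ML}. The passage from sublevel sets to oscillatory integrals is the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.

\section{A brief review of valuations}\label{sec-review}

\subsection{Definitions}
A \emph{function field} is a finitely generated extension $\K$ of $\R$. A valuation $w$ of $\K$ is \emph{divisorial} if $w=k\ord_D$, where $k>0$ is rational and $D$ is a prime divisor on a smooth model of $\K$. Its residue field is denoted by $\kappa(w)$. For a finite set of functions, or an ideal, $w(\cdot)$ denotes the least value of $w$.

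A field is \emph{real} if $-1$ is not a sum of squares in it, and a variety is real if its function field is. A real smooth variety has a Zariski dense set of real points. A smooth variety containing a real subvariety is real \cite{BCR}. We call $w$
\begin{itemize}
\item \emph{real} if $\kappa(w)$ is real;
\item \emph{invariant} if $-1$ is not a square in $\kappa(w)$, that is, if $D$ remains irreducible over $\mathbb C$.
\end{itemize}
A conic without real points shows that the second property is weaker than the first.

If $\omega$ is a nonzero rational form of top degree, the \emph{log discrepancy} of $w$ is $A_\omega(w)=k(1+\ord_D\omega)$. It does not change when $\omega$ and $w$ are extended to a finite extension of $\K$.

\begin{lemma}\label{lem-surface}
Let $\K_1$ have transcendence degree one, and let $w$ be a divisorial valuation of $\K_1(y)$ which is nontrivial on $\K_1$. If $w$ is invariant, then it is real.
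\end{lemma}

\begin{proof}
Let $\Gamma$ be the smooth projective curve of $\K_1$. The divisor of $w$ is either a fiber of $\Gamma\times\mathbb P^1\to\Gamma$ or the last exceptional curve in a sequence of point blow-ups. Hence $\kappa(w)$ is $\R(u)$ or $\mathbb C(u)$.
\end{proof}

\subsection{Discs}\label{subsec-discs}
Let $w_0$ be a divisorial valuation of $\K_0$, extended to an algebraic closure $\overline{\K}_0$. For $\alpha\in\overline{\K}_0$ and $\tau\in\mathbb Q$ put
\[
w_{\alpha,\tau}\Bigl(\sum b_k(z-\alpha)^k\Bigr)=\min_k\bigl(w_0(b_k)+k\tau\bigr).
\]
This valuation depends only on the disc $B(\alpha,\tau)=\{\zeta:w_0(\zeta-\alpha)\ge\tau\}$, which grows as $\tau$ decreases. Its restriction to $\K_0(z)$ is divisorial. Every divisorial valuation of $\K_0(z)$ is either trivial on $\K_0$ or of this form \cite{APZ}. We use the following facts.
\begin{enumerate}[(D1)]
\item If $\omega=\omega_0\wedge dz$, then $A_\omega(w_{\alpha,\tau})=A_{\omega_0}(w_0)+\tau$. Indeed, over $\K_0(\alpha)$ the valuation is monomial.
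\item For a polynomial $p$, the slope of $\tau\mapsto w_{\alpha,\tau}(p)$ is the number of roots of $p$ in $B(\alpha,\tau)$, counted with multiplicity.
\item If $\alpha\in\K_0$, the residue field of $w_{\alpha,\tau}$ on $\K_0(z)$ is $\kappa(w_0)(u)$ with $u$ transcendental.
\item The Galois group of the henselization of $(\K_0,w_0)$ permutes the discs. A disc fixed by this group meets $\K_0$: it contains the average of the conjugates of $\alpha$, and $\K_0$ is dense in its henselization.
\end{enumerate}

\subsection{Locally nilpotent derivations}
A derivation of a ring is \emph{locally nilpotent} if every element is killed by some power of it. We write $\mathcal L$ for the Lie derivative.

\begin{lemma}\label{lem-slice}
Let $G$ be an $\R$-algebra whose field of fractions is a function field $\K$, and let $\delta\ne0$ be a locally nilpotent derivation of $G$. Choose $b\in G$ with $\delta b\ne0=\delta^2b$, and put $z=b/\delta b$. Then $G[1/\delta b]=G_0[z]$, where $G_0$ is the kernel of $\delta$ in $G[1/\delta b]$. Thus $\K=\K_0(z)$ and $\delta=\partial_z$, where $\K_0$ is the field of fractions of $G_0$. A top-degree form $\omega$ with $\mathcal L_\delta\omega=0$ equals $\omega_0\wedge dz$ for a form $\omega_0$ of $\K_0$.
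\end{lemma}

\begin{proof}
The first assertions are the slice theorem \cite[Ch.\ 1]{Fre}. Write $\omega=u\,\eta\wedge dz$, with $\eta$ a form of $\K_0$. Then $\mathcal L_\delta\omega=0$ says that $\partial_zu=0$.
\end{proof}

\section{Resolutions and their dual complexes}\label{sec-resolution}

\subsection{Real divisors and integrability}
Let $\fm$ be the ideal of the origin in $\R[\x,t]$, where $\x=(x_1,x_2,x_3)$. Let $\VR$ be the set of real divisorial valuations of $\R(\x,t)$ which are centered at the origin. For any divisorial $w$ put
\[
a(w)=A_{d\x\wedge dt/t}(w).
\]
If $w$ is centered at the origin, then $a(w)\ge\sum_j w(x_j)>0$.

A \emph{log resolution} of finitely many $\fm$-primary ideals is a projective birational morphism $\pi:Y\to\mathbb A^4_{\R}$ with the following properties. The variety $Y$ is smooth, $\pi$ is an isomorphism away from the origin, the ideals become invertible on $Y$, and
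\[
\pi^{-1}\{t=0\}=E_0\cup E_1\cup\dots\cup E_r
\]
is a normal crossings divisor with smooth components. Here $E_0$ is the strict transform of $\{t=0\}$. By Hironaka's theorem, log resolutions exist and can be chosen to contain any given divisor over the origin. Put $v_i=\ord_{E_i}$, and note that $a(v_0)=0$.

For a divisorial valuation $w$ centered at the origin, and any $\fa$ among the resolved ideals,
\begin{equation}\label{eq-linear}
a(w)=e(w)+\sum_iw(E_i)\,a(v_i),\qquad w(\fa)=\sum_iw(E_i)\,v_i(\fa).
\end{equation}
Here $w(E_i)$ is the value of a local equation of $E_i$ at the center of $w$. The term $e(w)$ is nonnegative, and it vanishes exactly when $w$ is monomial at the generic point of a \emph{stratum}, that is, of a component of an intersection of some $E_i$ \cite[\S2.3]{KM}. If $w$ is real, then its center is real, and so is every $E_i$ with $w(E_i)>0$. A monomial valuation with positive integer weights at a real stratum is real.

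For an ideal $\fc$, let $|\fc|$ be the sum of the absolute values of a finite set of generators.

\begin{lemma}\label{lem-integrable}
Let $c>0$. If $|\fc|^{-c}|t|^{\eta-1}$ is integrable near the origin for every $\eta>0$, then $a(w)\ge c\,w(\fc)$ for all $w\in\VR$. The converse holds if $\fc$ is $\fm$-primary.
\end{lemma}

\begin{proof}
Let $w=\ord_D\in\VR$. Near a general real point of $D=\{u=0\}$, the measure $|\fc|^{-c}|t|^{\eta-1}d\x\,dt$ pulls back to a density comparable to
\[
|u|^{a(w)+\eta w(t)-cw(\fc)-1}.
\]
Letting $\eta\to0$ gives the first assertion. For the converse, pull back to a log resolution. Only real $E_i$ pass through real points of $Y$. The density is locally comparable to a monomial, and its exponents exceed $-1$ because $v_i(t)>0$ for every $i$.
\end{proof}

\subsection{The dual complex}
Let $\pi$ be a log resolution of $\fa$ and $\fb$, let $c_1,c_2$ be positive rational numbers, and put
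\[
\gamma_i=a(v_i)-c_1v_i(\fa)-c_2v_i(\fb),\qquad \mathcal N=\sum_{\gamma_i\le0}E_i .
\]
Since $\gamma_0=0$, the divisor $\mathcal N$ contains $E_0$. The \emph{dual complex} $\mathcal D(\mathcal N)$ is formed over $\mathbb C$. It has one vertex for each irreducible component of $\mathcal N$, and one $k$-cell for each irreducible component of an intersection of $k+1$ of them.

\begin{theorem}\label{thm-contractible}
The complex $\mathcal D(\mathcal N)$ is contractible.
\end{theorem}

\begin{proof}
See \S\ref{sec-appendix}.
\end{proof}

\begin{corollary}\label{cor-fixed}
Let $E\ne E_0$ be a real component of $\mathcal N$. Then, over $\mathbb C$, some stratum $W\subsetneq E$ of $\mathcal N$ is invariant under conjugation.
\end{corollary}

\begin{proof}
Conjugation acts simplicially on the barycentric subdivision of $\mathcal D(\mathcal N)$. By Smith's theorem, the fixed set of a simplicial involution of a finite contractible complex is acyclic modulo $2$, hence connected \cite[Ch.\ III]{Bre}. It contains the distinct vertices $E_0$ and $E$. It therefore meets the interior of a cell of positive dimension having $E$ as a vertex. That cell is invariant, and so is the corresponding stratum.
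\end{proof}

\section{An inequality for real divisors}\label{sec-main}

The goal of this section is the following algebraic form of Theorem \ref{thm-sublevel}. We write $F_M$ for the sum of the terms of degree less than $M$ in the Taylor series of $F$.

\begin{proposition}\label{prop-main}
Let $\ell_t(\x)=\sum_{k=1}^Kt^k\ell^{(k)}(\x)$, where each $\ell^{(k)}$ is affine. Let $\fq$ be an $\fm$-primary monomial ideal containing $(x_1,x_2,x_3)^M$. Put
\[
f=F_M-\ell_t,\qquad \fa=(f)+\fq .
\]
Then $a(w)\ge\min\{\mu_0(F),1\}\,w(\fa)$ for every $w\in\VR$.
\end{proposition}

The hypothesis on $F$ enters in one way only. Let $\fc=(F_M)+(x_1,x_2,x_3)^M$. Since $|F|\le C|\fc|$ near the origin, Lemma \ref{lem-integrable} gives
\begin{equation}\label{eq-unperturbed}
a(w)\ge\mu_0(F)\,w(\fc),\qquad w\in\VR .
\end{equation}
For the rest of the section we suppose that the proposition is false.

\subsection{The choice of a divisor}
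We order $\R^2$ lexicographically. Thus $(g,h)\preceq0$ means that $g<0$, or that $g=0$ and $h\le0$. The auxiliary ideal $\fb$ in the next lemma serves to break ties.

\begin{lemma}\label{lem-choice}
After replacing the data of Proposition \ref{prop-main} by other data of the same kind, we can find rational numbers $0<c<\min\{\mu_0(F),1\}$ and $\beta>0$, an $\fm$-primary ideal $\fb$, and an integer-valued $v\in\VR$ with the following properties. Put
\[
g(w)=a(w)-c\,w(\fa),\qquad h(w)=\beta\,w(\fa)-w(\fb),\qquad \Phi=(g,h).
\]
\begin{enumerate}[(a)]
\item $\Phi(v)=(0,0)$, and $g\ge0$ on $\VR$.
\item Up to scaling, only finitely many $w\in\VR$ satisfy $\Phi(w)\preceq0$.
\item $v(t)=1$, and $t^N\in\fq$ for $N=v(\fa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a log resolution of $\fa$, and let $c$ be the least value of $a(v_i)/v_i(\fa)$ over the real $E_i$ with $i\ge1$. By \eqref{eq-linear}, $g\ge0$ on $\VR$. Since the proposition fails, $c<\min\{\mu_0(F),1\}$.

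There is an effective exceptional divisor $B$ on $Y$ such that $-B$ is ample. Ampleness is an open condition, so we may assume that the ratios of the coefficients of $B$ to the numbers $v_i(\fa)$ are distinct. After passing to a multiple we have $\mathcal O_Y(-B)=\fb\mathcal O_Y$ for an $\fm$-primary ideal $\fb$. Among the real exceptional divisors with $g=0$, let $E$ be the one for which this ratio is largest. Call the ratio $\beta$, and put $v=\ord_E$. Then (a) holds, and $h>0$ at every other real exceptional divisor with $g=0$.

Let $w\in\VR$ satisfy $\Phi(w)\preceq0$. By \eqref{eq-linear}, $w$ is either a multiple of $v$ or monomial at a real component of $E\cap E_0$. In the second case, let $w'$ be the monomial valuation at that component with weights $1$ on $E$ and $k\ge v(\fa)$ on $E_0$. Then $a(w')=cv(\fa)$ and $w'(\fa)=v(\fa)\le w'(t)$. Since $F_M-f$ is divisible by $t$, we get $w'(\fc)\ge v(\fa)$. This contradicts \eqref{eq-unperturbed}, so (b) holds.

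It remains to arrange (c). Write $t=u\varpi^m$, where $v(\varpi)=1$ and $v(u)=0$. Fix an ordering of $\kappa(v)$ and a sign such that the residue of $\pm u$ is positive, and substitute $t=\pm s^m$. The positive $m$th root of this residue determines a real, integer-valued extension of $v$ to $\R(\x,s)$ with $v(s)=1$. Every real valuation of $\R(\x,s)$ restricts to a real one, and $a$ and $\Phi$ are unchanged by restriction. Each valuation has finitely many extensions. Hence (a) and (b) persist, and we rename $s$ as $t$.

Finally, add $t^N$ to $\fq$, where $N=v(\fa)$. This does not change $\Phi(v)$ and does not decrease $g$. If $w\in\VR$ has $g(w)\le0$ afterwards, then $w(\fa)$, and hence $\Phi(w)$, has not changed. So (a) and (b) persist again.
\end{proof}

\subsection{Directions at the divisor}
Fix these data and a log resolution $Y$ of $\fa$ and $\fb$ on which $v=\ord_E$. Let $\K=\kappa(v)$ be the function field of $E$. It is real and has transcendence degree $3$. A bar will denote the residue class in $\K$ of a function with $v\ge0$.

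Since $a(v)=cN$, the form $\Omega=t^{-cN}d\x\wedge dt/t$ has a simple pole along $E$. Let $\omega$ be its residue. Multiply generators of $\fa$ and $\fq$ by $t^{-N}$, and generators of $\fb$ by $t^{-\beta N}$. Their residue classes form finite subsets $\bar\fa$, $\bar\fq$, $\bar\fb$ of $\K$. We use monomial generators for $\fq$, including $t^N$, so that
\[
\bar\fa=\{p\}\cup\bar\fq,\qquad p=\overline{t^{-N}f},\qquad 1\in\bar\fq .
\]
For a divisorial valuation $w$ of $\K$ put
\[
g_E(w)=A_\omega(w)-c\,w(\bar\fa),\qquad h_E(w)=\beta\,w(\bar\fa)-w(\bar\fb),\qquad \Phi_E=(g_E,h_E).
\]

\begin{lemma}\label{lem-directions}
\begin{enumerate}[(a)]
\item No real divisorial valuation $w$ of $\K$ satisfies $\Phi_E(w)\preceq0$.
\item Some invariant divisorial valuation $w$ of $\K$ satisfies $\Phi_E(w)\preceq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisors of $\omega$, $\bar\fa$ and $\bar\fb$ on $E$ are supported on the sets $E_i\cap E$, $E_i\neq E$. Along such a set, $A_\omega$ equals $a(v_i)-cNv_i(t)$. The orders of $\bar\fa$ and $\bar\fb$ there are $v_i(\fa)-Nv_i(t)$ and $v_i(\fb)-\beta Nv_i(t)$. So $\Phi_E$ takes the value $\Phi(v_i)$ there. As in \eqref{eq-linear},
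\begin{equation}\label{eq-onE}
\Phi_E(w)=(e_E(w),0)+\sum_{E_i\ne E}w(E_i\cap E)\,\Phi(v_i),
\end{equation}
where $e_E(w)\ge0$ vanishes exactly when $w$ is monomial at a stratum inside $E$.

(a) Suppose that $w$ is real and $\Phi_E(w)\preceq0$. The $E_i$ through the center of $w$ are real, so they have $g(v_i)\ge0$. By \eqref{eq-onE}, $e_E(w)=0$ and one of them satisfies $\Phi(v_i)\preceq0$. The component of $E\cap E_i$ through the center is real. The monomial valuations at this component with weights $(1,k)$, $k\ge1$, contradict Lemma \ref{lem-choice}(b).

(b) Choose a rational $\eta>0$ so small that $c-\eta\beta>0$, and that $g(v_i)+\eta h(v_i)\le0$ implies $\Phi(v_i)\preceq0$ for each $i$. Apply Corollary \ref{cor-fixed} with $c_1=c-\eta\beta$ and $c_2=\eta$, so that $\gamma_i=g(v_i)+\eta h(v_i)$. Let $w$ be the order of vanishing along the resulting stratum $W\subsetneq E$. Its divisor is a projective bundle over $W$, so $w$ is invariant. It is monomial at $W$, and \eqref{eq-onE} gives $\Phi_E(w)\preceq0$.
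\end{proof}

\subsection{Two derivations}
The next lemma is the only place where we use that $\ell_t$ is affine.

\begin{lemma}\label{lem-structure}
There are subfields $\K_1\subset\K_0=\K_1(y)\subset\K=\K_0(z)$, with $\K_1$ of transcendence degree one, such that:
\begin{enumerate}[(a)]
\item $\omega=\omega_1\wedge dy\wedge dz$ for a form $\omega_1$ of $\K_1$, and $\bar\fq\subset\K_1[y]$.
\item $p\in\K_1[y,z]$. Its degree $j$ in $z$ satisfies $cj\ge1$ and $2\le j\le4$, and its leading coefficient lies in $\K_1$.
\item If $j=4$, then $p$ is a real multiple of $z^4+b_2z^2+b_1z+b_0$ with $b_2\in\K_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a derivation $\partial$ of $\R(\x,t)$ \emph{tangent} if $v(\partial u)\ge v(u)$ for all $u$. Equivalently, it is regular and tangent to $E$ at the generic point of $E$. A tangent derivation induces a derivation $\bar\partial$ of $\K$, and the residue of $\mathcal L_\partial\Omega$ is $\mathcal L_{\bar\partial}\omega$. For each $\partial\neq 0$ there is a least integer $m$ such that $t^m\partial$ is tangent. We note that
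\begin{equation}\label{eq-minimal}
\text{if $\partial$ is tangent, $\bar\partial=0$ and $v(\partial t)\ge2$, then $t^{-1}\partial$ is tangent.}
\end{equation}
Let $G\subset\K$ be the ring of all classes $\overline{t^{-n}u}$, where $u\in\R[\x,t]$ and $v(u)\ge n$. Its field of fractions is $\K$.

\medskip\noindent\emph{The first derivation.}
Let $m$ be the least integer such that $D=t^m\partial_t$ is tangent. Testing on $t$ shows that $m\ge1$. Suppose that $m=1$. The identity
\[
F_M=\prod_{k=1}^K\Bigl(1-\frac{t\partial_t}{k}\Bigr)f
\]
then gives $v(F_M)\ge v(f)\ge N$. Hence $v(\fc)\ge N$, and \eqref{eq-unperturbed} gives $c\ge\mu_0(F)$, which is false. So $m\ge2$.

By \eqref{eq-minimal}, $\bar D\ne0$. The form $\mathcal L_D\Omega$ is a constant multiple of $t^{m-1}\Omega$, so $\mathcal L_{\bar D}\omega=0$. Since $v(Dt/t)>0$, induction on $k$ gives
\begin{equation}\label{eq-iterates}
\bar D^k\,\overline{t^{-n}u}=\overline{t^{km-n}\partial_t^ku}\qquad\text{if }v(u)\ge n .
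\end{equation}
Thus $\bar D$ is locally nilpotent on $G$, and it kills every element of $\bar\fq$.

By Lemma \ref{lem-slice} we can write $\K=\K_0(z)$ and $\omega=\omega_0\wedge dz$, with $p\in\K_0[z]$ and $\bar\fq\subset\K_0$. Let $j$ be the degree of $p$, with $j=0$ if $p=0$. The valuation $w_\infty=-\deg_z$ has residue field $\K_0$, so it is real, and $g_E(w_\infty)=-1+cj$. Lemma \ref{lem-directions}(a) forces $cj\ge1$. Since $c<1$, we have $j\ge2$.

For $1\le k\le j$, equation \eqref{eq-iterates} shows that $l_k=\bar D^kp$ is the class of
\[
L_k=-t^{km-N}\partial_t^k\ell_t ,
\]
which is affine in $\x$. The affine functions form a space of dimension $4$ over $\R(t)$, and classes independent over $\R$ come from functions independent over $\R(t)$. So the classes of affine functions span a real space of dimension at most $4$, which contains $1$. The $l_k$ have the distinct degrees $j-1,\dots,0$ in $z$. Hence $j\le4$. If $j=4$, then $1$ lies in the span of the $l_k$, and so $l_4\in\R$.

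We now take $b=l_{j-1}$ in Lemma \ref{lem-slice}. Then $z=l_{j-1}/l_j$ and $G[1/l_j]=G_0[z]$.

\medskip\noindent\emph{The second derivation.}
Two affine functions of three variables are annihilated by a common direction. We can therefore choose $\partial=\sum_ie_i(t)\partial_{x_i}\ne0$, with $e_i\in\R[t,t^{-1}]$, such that
\[
\partial L_{j-1}=\partial L_j=0\quad\text{if }j\le3,\qquad \partial L_2=\partial L_3=0\quad\text{if }j=4 .
\]
Multiply $\partial$ by the least power of $t$ that makes it tangent. By \eqref{eq-minimal}, $\bar\partial\ne0$. Clearly $\bar\partial$ is locally nilpotent on $G$, and $\mathcal L_{\bar\partial}\omega=0$. In both cases $\bar\partial$ kills $l_{j-1}$ and $l_j$. So it kills $z$ and is locally nilpotent on $G_0[z]$.

On $G_0$ write $\bar\partial=\sum_{k\ge k_0}z^k\delta_k$, where the $\delta_k$ are derivations of $G_0$ and $\delta=\delta_{k_0}\ne0$. The sum is finite because $\K_0$ is finitely generated. For $u\in G_0$ we have
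\[
\bar\partial^nu\equiv z^{nk_0}\delta^nu \pmod{z^{nk_0+1}},
\]
so $\delta$ is locally nilpotent. Also
\[
0=\mathcal L_{\bar\partial}\omega=\sum_kz^k(\mathcal L_{\delta_k}\omega_0)\wedge dz,
\]
so $\mathcal L_\delta\omega_0=0$. Apply Lemma \ref{lem-slice} to $\delta$. It gives $\K_0=\K_1(y)$, $G_0\subset\K_1[y]$ and $\omega_0=\omega_1\wedge dy$, where $\K_1$ is the kernel of $\delta$ in $\K_0$.

The leading coefficient $l_j/j!$ of $p$ is killed by $\bar\partial$, hence by $\delta$. This proves (a) and (b). If $j=4$, then $\partial_z^3p=l_4z$, so $p$ has no cubic term. Moreover $l_2=\partial_z^2p=l_4(6z^2+b_2)/12$ is killed by $\bar\partial$. Hence so is $b_2$, which proves (c).
\end{proof}

\subsection{Proof of Proposition \ref{prop-main}}
Let $w$ be the invariant valuation of Lemma \ref{lem-directions}(b), and let $w_0$ be its restriction to $\K_0$. We show that every possibility for $w_0$ leads to a contradiction.

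Suppose first that $w_0$ is trivial. If $w$ is a multiple of $w_\infty$, then it is real, contrary to Lemma \ref{lem-directions}(a). Otherwise $w$ is a multiple of the order at an irreducible polynomial in $z$. Then $A_\omega(w)>0$ and $w(\bar\fa)=0$, so $g_E(w)>0$, which is false.

Thus $w=w_{\alpha,\tau}$ as in \S\ref{subsec-discs}, and by (D1)
\begin{equation}\label{eq-disc}
g_E(w_{\alpha,\tau})=A_{\omega_0}(w_0)+\tau-c\min\{w_{\alpha,\tau}(p),\,w_0(\bar\fq)\}.
\end{equation}

\medskip\noindent\emph{Case 1: $w_0$ is trivial on $\K_1$ and $w_0(y)\ge0$.}
Then $w_0$ is a multiple of the order at an irreducible polynomial in $y$. By Lemma \ref{lem-structure}, $A_{\omega_0}(w_0)>0$ and $w_0(\bar\fq)=0$. The coefficients of $p$ have $w_0\ge0$, and the leading one has $w_0=0$. Note that $\tau\ge w(z)$. If $w(z)\ge0$, then $w(p)\ge0$ and \eqref{eq-disc} is positive. If $w(z)=-\nu<0$, then $w(p)=-j\nu$, and \eqref{eq-disc} exceeds $-\nu+cj\nu\ge0$. Both contradict $g_E(w)\le0$.

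\medskip\noindent\emph{Case 2: $w_0$ is a multiple of $-\deg_y$, or is nontrivial on $\K_1$.}
Now $w_0$ is real. In the first situation its residue field is $\K_1\subset\K$. In the second, $w_0$ is invariant because $\kappa(w_0)\subset\kappa(w)$, and Lemma \ref{lem-surface} applies.

Let $\tau'\le\tau$ be the largest number for which the disc $B=B(\alpha,\tau')$ contains at least two roots of $p$, counted with multiplicity. It exists because $j\ge2$. Put $w'=w_{\alpha,\tau'}$. By (D2) and \eqref{eq-disc},
\[
g_E(w')\le g_E(w)-(1-c)(\tau-\tau').
\]
So either $w'=w$ or $g_E(w')<0$. In both events $\Phi_E(w')\preceq0$, and therefore $w'$ is not real. By (D3) and (D4), the disc $B$ has a conjugate $B^*\neq B$. This conjugate is disjoint from $B$ and also contains two roots of $p$. Hence $j=4$.

Let $r_1,r_2\in B$ and $r_3,r_4\in B^*$ be the roots, and put $\tau_0=w_0(r_1-r_3)<\tau'$. By Lemma \ref{lem-structure}(c) the roots have sum zero. It follows that $w_0(r_1+r_3)\ge\tau'$ and $w_0(r_k)=\tau_0$ for all $k$. Since $b_2=-\frac12\sum r_k^2$,
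\[
w_0\bigl(r_1^2+b_2/2\bigr)\ge\tau_0+\tau' .
\]
Thus one square root $r$ of $-b_2/2$ lies in $B$, and $w_0(r)=\tau_0$. In particular $w'=w_{r,\tau'}$, where $r$ is algebraic over $\K_1$.

Suppose that $w_0$ is a multiple of $-\deg_y$. Then $\tau_0=w_0(r)=0$, so $w_{r,\tau''}(p)\ge0\ge w_0(\bar\fq)$ for all $\tau''\ge0$. By \eqref{eq-disc},
\[
g_E(w_{r,0})=g_E(w')-\tau'<0 .
\]
But $w_{r,0}=w_{0,0}$ is real by (D3). This contradicts Lemma \ref{lem-directions}(a).

Suppose finally that $w_0$ is nontrivial on $\K_1$. We have $w_{\alpha,\tau}(z-r)\ge\tau'>w_0(r)$, so $r/z$ has residue class $1$, and its square lies in $\K$. By Hensel's lemma, adjoining $r$ to $\K$ does not enlarge the residue field of $w_{\alpha,\tau}$. Hence the restriction of $w_0$ to $\K_0(r)=\K_1(r)(y)$ is invariant. By Lemma \ref{lem-surface} it is real. Now (D3), applied over $\K_0(r)$, shows that $w'=w_{r,\tau'}$ is real. This last contradiction proves the proposition. \qed

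\section{Proof of Theorems \ref{thm-fourier} and \ref{thm-sublevel}}\label{sec-proofs}

After a dilation, $F$ is analytic near $[-1,1]^3$. In this section \emph{subanalytic} means globally subanalytic. We use the following standard facts \cite{DM}. Suprema of bounded subanalytic functions are subanalytic. A point in the closure of a subanalytic set is the endpoint of an analytic arc in the set. A positive subanalytic function of $\epsilon$ is asymptotic to a constant times a rational power of $\epsilon$ as $\epsilon\to0$, and only finitely many powers occur in a subanalytic family.

\begin{lemma}\label{lem-volume}
For a subanalytic family of sets $S_y\subset[-1,1]^3$, there is a subanalytic function $0\le V\le8$ such that
\[
V(y)\le|S_y|\le CV(y)\bigl(1+\log(8/V(y))\bigr)^2 .
\]
\end{lemma}

\begin{proof}
For $u:[-1,1]\to[0,4]$ put $Wu=\sup_{s>0}s\,|\{u\ge s\}|$. Then
\[
Wu\le\int u\le\int_0^4\min\{2,Wu/s\}\,ds=\Psi(Wu),\qquad\Psi(s)=s\bigl(1+\log(8/s)\bigr).
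\]
A subanalytic subset of the line is a finite union of intervals and points, so its length depends subanalytically on parameters. Hence $W$ preserves subanalyticity. Let $u(y,x_1,x_2)$ be the length of the fiber of $S_y$ over $(x_1,x_2)$. Define $V$ by applying $W$ to $u$, first in $x_2$ and then in $x_1$. Since $\Psi$ is increasing and concave on $[0,8]$, Jensen's inequality gives $V\le|S_y|\le2\Psi(\Psi(V)/2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-sublevel}}
Put $\|\ell\|=\max\{|\ell(\mathbf 0)|,|\nabla\ell|\}$. Let $V(\ell,\epsilon,r)$ be the function given by Lemma \ref{lem-volume} for the sets
\[
\{\x:|\x|\le r,\ |F(\x)-\ell(\x)|\le\epsilon\},\qquad 0<r<1 .
\]
For each $r$ we have $\sup_{\|\ell\|\le r}V(\ell,\epsilon,r)\sim C_r\epsilon^{e(r)}$ as $\epsilon\to0$, and $e(r)$ takes finitely many values. We claim that $e(r)\ge\mu$ for some $r$.

Otherwise there is a rational $c<\mu$ with $e(r)<c$ for all $r$. The origin then lies in the closure of the subanalytic set
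\[
\{(\ell,\epsilon,r):0<\epsilon\le r,\ \|\ell\|\le r,\ V(\ell,\epsilon,r)\ge\epsilon^c\}.
\]
Choose an analytic arc $(\ell_t,\epsilon(t),r(t))$ which starts at the origin and lies in this set for small $t>0$. The sets
\[
S_t=\{\x:|\x|\le r(t),\ |F(\x)-\ell_t(\x)|\le\epsilon(t)\}
\]
satisfy $|S_t|\ge\epsilon(t)^c$. Both $r(t)$ and $\epsilon(t)$ are comparable to positive powers of $t$. So we can fix $M$ with $r(t)^M+t^M=O(\epsilon(t))$.

Let $\fa=(f)+\fm^M$, where $f$ is obtained from $F-\ell_t$ by discarding the terms of degree at least $M$ in $\x$ from $F$ and those of degree at least $M$ in $t$ from $\ell_t$. Then $|\fa|\le C\epsilon(t)$ on $S_t$. By Proposition \ref{prop-main} and Lemma \ref{lem-integrable}, the function $|\fa|^{-\mu}|t|^{\eta-1}$ is integrable near the origin for every $\eta>0$. Hence
\[
\int_0^{t_0}\epsilon(t)^{c-\mu}\,t^{\eta-1}\,dt<\infty
\]
for some $t_0>0$. This is false for small $\eta$, and the claim follows.

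Fix $r$ with $e(r)\ge\mu$. Lemma \ref{lem-volume} gives the required bound on $\{|\x|\le r\}$ when $\|\ell\|\le r$. Let $U$ be a smaller ball, of radius at most $1/2$, on which $|F|$ and $|\nabla F|$ are at most $r/4$. If $|\nabla\ell|>r$, then $F-\ell$ has derivative at least $r/2$ in a fixed direction on $U$. If $|\nabla\ell|\le r<|\ell(\mathbf 0)|$, then $|F-\ell|\ge r/4$ on $U$. In both cases the sublevel set has measure $O(\epsilon)$. \qed

\subsection{Proof of Theorem \ref{thm-fourier}}
Given $\eta_0>0$, we can shrink $U$ so that $|\nabla F|<\eta_0/2$ on $U$. Integration by parts then gives rapid decay when $|\xi|\ge\eta_0|\lambda|$. So we may assume that $|\xi|\le\eta_0|\lambda|$ and that $|\lambda|$ is large.

\medskip\noindent\emph{Case 1: the Hessian matrix vanishes at the origin.}
Here $|F|\le C|\x|^3$, so $\mu_0=\mu_0(F)\le1$. We first prove \eqref{eq-fourier} with $\mu_0$ in place of $\rho_0$, following \cite{BGZZ}. Take $U$ to be a cube on which Theorem \ref{thm-sublevel} holds. For a box $Q\subset U$ put
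\[
\varphi=\lambda F+\xi\cdot\x,\qquad m(s)=|\{\x\in Q:s\le\varphi(\x)\le s+1\}| .
\]
By Fubini's theorem,
\[
\int_{\R}e^{is}m(s)\,ds=\Bigl(\int_{-1}^0e^{is}\,ds\Bigr)\int_Qe^{i\varphi}\,d\x .
\]
Volumes of subanalytic families are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{CLR,DMM}. Hence the number of intervals of monotonicity of $m$ is bounded independently of $\lambda$, $\xi$ and $Q$. An integration by parts and Theorem \ref{thm-sublevel} give
\[
\Bigl|\int_Qe^{i\varphi}\,d\x\Bigr|\le C\sup m\le C|\lambda|^{-\mu_0}(\log|\lambda|)^2 .
\]
The amplitude $\chi$ is an integral of indicator functions of boxes against $\partial_1\partial_2\partial_3\chi$. The estimate for $\mathcal I$ follows, and so does $\rho_0\ge\mu_0$.

Suppose that $\rho_0>\mu_0$. Choose $\rho\ne1$ between them, and $\chi\ge0$ of small support with $\chi(\mathbf 0)>0$. Let $\theta$ be a Schwartz function with $\theta\ge1_{[-1,1]}$. Fourier inversion gives
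\begin{equation}\label{eq-lower}
\int_{|F|\le\epsilon}\chi\le\int\theta(F/\epsilon)\chi\le C\epsilon\int|\hat\theta(\epsilon\lambda)|\,|\mathcal I(\lambda,\mathbf 0)|\,d\lambda\le C\epsilon^{\min\{\rho,1\}} .
\end{equation}
If $\mu_0<1$, this contradicts the definition of $\mu_0$.

If $\mu_0=1$, the cubic part $P$ of $F$ is nonzero and changes sign. Choose a thin cylinder avoiding the origin, with $P>0$ on one closed end and $P<0$ on the other. On its dilate by a small factor $r$ we have $|\nabla F|\le Cr^2$, and $F$ has opposite signs and size comparable to $r^3$ at the two ends. If $r^3\ge C\epsilon$, the dilate therefore contains a part of $\{|F|\le\epsilon\}$ of measure at least $C^{-1}r^2\cdot\epsilon r^{-2}$. There are at least $C^{-1}\log(1/\epsilon)$ disjoint dilates of this kind. This again contradicts \eqref{eq-lower}. Hence $\rho_0=\mu_0$.

\medskip\noindent\emph{Case 2: the Hessian matrix is nonzero.}
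After a rotation, $\partial_3^2F(\mathbf 0)\ne0$. For small $\eta=\xi/\lambda$, let $G_\eta(x_1,x_2)$ be the critical value of $F+\eta\cdot\x$ as a function of $x_3$. It is analytic in $(x_1,x_2,\eta)$. By stationary phase,
\[
\mathcal I(\lambda,\xi)=|\lambda|^{-1/2}\int e^{i\lambda G_\eta}\,b\,dx_1\,dx_2 ,
\]
where $b$ has small support and is bounded in every $C^k$, uniformly in $\lambda$ and $\eta$.

Karpushkin's theorem \cite{Kar} states that, for a nonconstant analytic phase $G_0$ in two variables with a critical point at the origin, such integrals are $O(|\lambda|^{-\rho_0(G_0)}\log|\lambda|)$. The bound is uniform over real-analytic phases close to $G_0$ on a fixed complex neighborhood, and over amplitudes of small support that are bounded in a fixed $C^k$. If $G_0\equiv0$, we use the trivial bound and put $\rho_0(G_0)=0$. We obtain \eqref{eq-fourier} with the exponent $\frac12+\rho_0(G_0)$.

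In suitable analytic coordinates $F=G_0(x_1,x_2)\pm u^2$. Amplitudes of product form show that $\rho_0(F)\le\frac12+\rho_0(G_0)$, so this exponent equals $\rho_0(F)$. \qed

\subsection{Proof of the corollaries}
Theorem \ref{thm-fourier} holds for every amplitude supported near a given $y\in S$, and in every direction. So $\rho(y')\ge\rho(y)$ for all $y'$ near $y$. A partition of unity completes the proof of Corollary \ref{cor-surface}.

In Corollary \ref{cor-max}, the necessity of \eqref{eq-IS} is due to Iosevich and Sawyer \cite{IS1}. Conversely, call $y\in S$ \emph{transversal} if its affine tangent plane misses the origin. At such a point \eqref{eq-IS} gives $\mu_0\ge1/2$. Hence $\rho(y)\ge1/2$, by the two cases above. Corollary \ref{cor-surface} now gives $\widehat{\psi\,d\sigma}(\zeta)=O(|\zeta|^{-1/p})$ for every $p>2$ and every smooth $\psi$ supported in the set of transversal points. By \cite[\S1.2]{LLOO}, for a compact analytic hypersurface this property implies that $\mathcal M$ is bounded on $L^p$ for all $p>2$. \qed

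\section{Comparison with other perturbations and dimensions}\label{sec-comparison}

\subsection{Nonlinear perturbations}
The mechanism of Varchenko's example is visible in the family
\[
f=(x_1^2+x_2^2+x_3^2-t^2)^k,\qquad k\ge2 .
\]
The integrability index is $3/(2k)$ for $t=0$ and $1/k$ for $t\ne0$. The sublevel sets responsible for the drop are thin shells around the sphere of radius $t$. The corresponding divisors still have the first derivation of Lemma \ref{lem-structure}, but its field of constants is the function field of a sphere. The conic at infinity of this sphere is invariant and has no real points. For an affine perturbation, the second derivation replaces the sphere by $\Gamma\times\mathbb A^1$, and Lemma \ref{lem-surface} excludes such a conic.

\subsection{A counterexample in four variables}
With one more variable, the same shells can be produced by a linear perturbation. Let
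\[
F(\x,x_4)=x_4^2+\bigl(x_1^2+x_2^2+x_3^2-x_4\bigr)^4 .
\]
Near the origin $F$ is comparable to $x_4^2+|\x|^8$. Hence $\mu_0(F)=\frac12+\frac38=\frac78$, and $\rho_0(F)=\frac78$ by \cite[Corollary 1.3]{CGP}. For small $s>0$,
\[
F-(2sx_4-s^2)=(x_4-s)^2+(|\x|^2-x_4)^4 .
\]
At a point where $x_4=s=|\x|^2$, the two expressions in parentheses are part of a coordinate system. Both indices of the perturbed phase equal $\frac12+\frac14=\frac34$ there. Such points accumulate at the origin, so Theorems \ref{thm-fourier} and \ref{thm-sublevel} fail for $n=4$. Adding variables on which $F$ does not depend gives the same failure for every $n\ge4$.

\section{Appendix: Proof of Theorem \ref{thm-contractible}}\label{sec-appendix}

We work over $\mathbb C$, with the terminology of \cite{KM}, and replace each $E_i$ by its irreducible components. Put $X=\mathbb C^4$ and $H=\{t=0\}$. The symbol $\equiv$ denotes numerical equivalence over $X$. We use three results.
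\begin{enumerate}[(M1)]
\item For a $\mathbb Q$-factorial klt pair which is projective and birational over $X$, the minimal model program with scaling over $X$ exists and terminates \cite[Corollary 1.4.2]{BCHM}.
\item Consider a divisorial contraction or flip of a dlt pair $(Y,\Theta)$, associated with a $(K_Y+\Theta)$-negative extremal ray $R$. If some component of $\lfloor\Theta\rfloor$ is positive on $R$, then $\mathcal D(\lfloor\Theta\rfloor)$ collapses to the dual complex of the new pair \cite[Theorem 19]{DFKX}.
\item An exceptional divisor whose negative is nef over $X$ is effective \cite[Lemma 3.39]{KM}.
\end{enumerate}

The sheaves $\fa\mathcal O_Y$ and $\fb\mathcal O_Y$ are globally generated. By Bertini's theorem there is a $\mathbb Q$-divisor $L$, with coefficients in $(0,1)$, such that $L+\sum E_i$ has simple normal crossings and
\[
L\equiv-\sum_i\bigl(c_1v_i(\fa)+c_2v_i(\fb)\bigr)E_i .
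\]
Since $K_Y\equiv\sum(a(v_i)-1)E_i$, we have $K_Y+L\equiv\sum(\gamma_i-1)E_i$. Choose a rational $\eta\in(0,1)$ smaller than every positive $\gamma_i$, and put
\[
\Theta=L+\mathcal N+(1-\eta)\sum_{\gamma_i>0}E_i .
\]
The pair $(Y,\Theta)$ is dlt, $\lfloor\Theta\rfloor=\mathcal N$, and
\[
K_Y+\Theta\equiv P-Q,\qquad P=\sum_{\gamma_i>0}(\gamma_i-\eta)E_i,\qquad Q=\sum_{\gamma_i\le0}(-\gamma_i)E_i .
\]
Both $P$ and $Q$ are effective and exceptional.

The divisor $\pi^*H\equiv0$ has support $\bigcup E_i$. Subtracting a small multiple of it from $\Theta$ gives a klt pair. By (M1) we can therefore run a terminating $(K_Y+\Theta)$-minimal model program over $X$. We keep the same letters for strict transforms. At each step the ray $R$ satisfies $(P-Q)\cdot R<0$, and there are two possibilities.
\begin{itemize}
\item If $Q\cdot R>0$, a component of $\mathcal N$ is positive on $R$, and (M2) applies.
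\item Otherwise $P\cdot R<0$, and the contracted locus lies in the support of $P$. The components of $P$ occur in the fractional part of $\Theta$, so they contain no log canonical center of the dlt pair. The step is thus an isomorphism at the generic point of every stratum of $\mathcal N$. It creates no new strata, since discrepancies increase over the modified locus. The dual complex is unchanged.
\end{itemize}
In either case the homotopy type of $\mathcal D(\mathcal N)$ is preserved. On the final model $Y'$, the divisor $P-Q$ is nef over $X$. By (M3), $P$ has been contracted. Hence $\mathcal N$ is now the full support of the pullback of $H$.

The pair $(Y',\mathcal N)$ is dlt, and $K_{Y'}+\mathcal N\equiv\sum a(v_i)E_i$, where $a(v_i)>0$ for each exceptional $E_i$. As before, run a terminating minimal model program for this pair over $X$. Each ray is negative on some component of $\mathcal N$. It is trivial on the pullback of $H$, so it is positive on another component, and (M2) applies at every step. By (M3) all exceptional divisors are eventually contracted. Since $X$ is smooth, the program ends with $(X,H)$, whose dual complex is a point. \qed

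\end{document}
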